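\documentclass[leqno,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\def\T{\mathbb T}
\def\G{\mathbb G}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\Q{\mathbf Q}
\def\B{\mathsf B}
\def\W{\mathcal W}
\def\C{\mathcal C}
\def\U{\mathcal U}
\def\E{{\rm E}}
\def\P{{\rm P}}
\def\ee{{\rm e}}
\def\dist{{\rm dist}}
\def\eps{\varepsilon}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\ind}[1]{{\bf 1}_{\{#1\}}}

\title{Scaling limit of the critical biased random walk on the tree of self-avoiding walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract}. We study the critical biased random walk on the tree of self-avoiding walks of a Cayley graph, and its lazy version, the Berretti--Sokal chain. The bubble condition alone implies that the rescaled trace converges to the Brownian forest, with an explicit variance. On $\Z^d$, $d\ge5$, the moving self-avoiding walk converges to the Brownian snake. Both results come from a deterministic criterion that applies to any tree.

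\medskip
\noindent{\bf Keywords}. Biased random walk, self-avoiding walk, Brownian snake, scaling limit.

\medskip
\noindent{\bf Mathematics Subject Classification (2020)}. 60F17, 60J10, 60K35, 82B41.

\section{Introduction}

Let $\G$ be an infinite group with identity $o$, and let $S\not\ni o$ be a finite symmetric set of generators. The main example is $\Z^d$ with its $2d$ unit vectors. For a word $x$ over $S$, we write $|x|$ for its length, $x|_j$ for its first $j$ letters (all of them if $j\ge|x|$), and $\bar x\in\G$ for the product of its letters. The \emph{sites} of $x$ are the points $\overline{x|_j}$, $0\le j\le|x|$, and $x$ is \emph{self-avoiding} if they are distinct.

The self-avoiding words form a tree $\T$, rooted at the empty word $e$. The parent $x_*$ of $x$ is obtained by erasing its last letter, and $e_*:=e$. Let $\nu(x)$ be the number of children of $x$, $c_n$ the number of vertices of height $n$, and $\mu:=\lim c_n^{1/n}$ the connective constant. The $\lambda$-biased random walk starts from $e$ and has transitions
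\begin{equation}\label{eq:walk}
\P(X_{n+1}=x_*\mid X_n=x)=\frac{\lambda}{\lambda+\nu(x)},\qquad
\P(X_{n+1}=y\mid X_n=x)=\frac1{\lambda+\nu(x)}
\end{equation}
for each child $y$ of $x$. If $\nu(x)$ is replaced by $|S|$, and the chain stays at $x$ with the remaining probability, one gets the Monte Carlo algorithm of Berretti and Sokal \cite{BS}: a polymer grows and shrinks at its tip, and moves that create an intersection are rejected. By Lyons \cite{Lyons}, both chains are transient for $\lambda<\mu$ and recurrent for $\lambda>\mu$. We are interested in $\lambda=\mu$.

On Galton--Watson trees the critical walk is well understood. Let $\mathcal R_n:=\{X_k,\,k\le n\}$ be the trace, with the distance of the tree. Let $|{\bf B}|$ be a reflected Brownian motion on $[0,1]$. The Brownian forest $\mathcal T_{|{\bf B}|}$ is the quotient of $[0,1]$ by the pseudo-distance $|B_s|+|B_t|-2\min_{[s,t]}|B|$.

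\medskip
{\bf Theorem [Peres, Zeitouni \cite{PZ}; A\"id\'ekon, de Raph\'elis \cite{AR}]} {\it Take a Galton--Watson tree with mean $m>1$ and finite variance, $\lambda=m$ and $\sigma^2=m(m-1)/E[\nu(\nu-1)]$. Almost surely on survival, the biased walk satisfies
\begin{equation}\label{eq:main}
\frac1{\sqrt{\sigma^2n}}\Big(\{|X_{\fl{nt}}|\}_{t\in[0,1]},\,\mathcal R_n\Big)\Rightarrow\big(|{\bf B}|,\mathcal T_{|{\bf B}|}\big)
\end{equation}
for the product of the Skorokhod and Gromov--Hausdorff topologies.}

\medskip
The height was treated in \cite{PZ} under exponential moments, and the statement above is from \cite{AR}. Related limit theorems are known for multi-type trees \cite{DS}, in the subdiffusive regime \cite{dR} and for branching random walks \cite{DK}. All these works rely on the independence of disjoint subtrees. The tree $\T$ has no such structure: it is deterministic, and the subtree above $x$ depends on every letter of $x$.

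For $\T$, Berretti and Sokal predicted from a random walk heuristic that the autocorrelation time is of the order of the squared mean length. Lawler and Sokal \cite{LS} and Sokal and Thomas \cite{ST} proved bounds that confirm this order when $c_n\asymp\mu^n$. See also \cite[Chapter 9]{MS}, and Beffara and Huynh \cite{BH} for the transient regime. We are not aware of an earlier scaling limit for these chains on a lattice.

Our assumption is the \emph{bubble condition}
\begin{equation}\label{eq:bubble}
\B:=\sum_{v\in\G}G(v)^2<\infty,\qquad\text{where}\quad G(v):=\sum_{x\in\T:\ \bar x=v}\mu^{-|x|}.
\end{equation}
It holds on $\Z^d$ for $d\ge5$ (Hara and Slade \cite{HS}). It also holds whenever the Cayley graph has a transitive nonunimodular group of automorphisms, for instance on the product of a regular tree of degree at least $3$ with $\Z^d$ (Hutchcroft \cite{Hut}).

We show in Section~\ref{s:infinite} that under (\ref{eq:bubble}) the probability measures proportional to $\mu^{-|x|}\ind{|x|\le N}$ converge locally to a law $\Q$ on infinite self-avoiding words. Write $x\perp y$ if $o$ is the only common site of $x$ and $y$, and set $p(x):=\Q(\omega:\omega\perp x)$. Define
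\begin{equation}\label{eq:sigma}
\sigma^2:=\frac2\kappa\,\frac{\Q[p]^2}{\Q[p^2]},
\end{equation}
with $\kappa:=2$ for the walk (\ref{eq:walk}) and $\kappa:=1+|S|/\mu$ for the Berretti--Sokal chain.

\begin{theorem}\label{t:main}
Assume (\ref{eq:bubble}) and let $\lambda=\mu$. Then $\sigma^2\in(0,\infty)$, and the convergence (\ref{eq:main}) holds for the biased walk on $\T$ and for the Berretti--Sokal chain.
\end{theorem}

The function $p/\Q[p]$ takes the place of the Kesten--Stigum limit of a Galton--Watson tree, whose second moment is $E[\nu(\nu-1)]/(m(m-1))$. No rate of convergence in (\ref{eq:bubble}) is needed, and the proof does not use the lace expansion.

On $\Z^d$ we can follow the whole polymer. Let $\W$ be the set of continuous paths $w:[0,\zeta_w]\to\R^d$ with $w(0)=0$, with the complete metric
$$\dist(w,w'):=|\zeta_w-\zeta_{w'}|+\sup_{r\ge0}|w(r\wedge\zeta_w)-w'(r\wedge\zeta_{w'})|.$$
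Le Gall's Brownian snake \cite[Chapter IV]{LG} is a continuous Markov process $(W_t)$ in $\W$. We take its lifetime to be $\zeta_t=\sigma|B_t|$. Given $\zeta$ and the past up to time $s<t$, the path $W_t$ is obtained by cutting $W_s$ at length $\min_{[s,t]}\zeta$ and extending it to length $\zeta_t$ by an independent standard Brownian motion. Let $D$ be the diffusion constant of Theorem~A below. For $x\in\T$, let $\gamma_N(x)\in\W$ be the piecewise linear path of lifetime $|x|/N$ with value $\sqrt{d/(DN)}\;\overline{x|_j}$ at time $j/N$.

\begin{theorem}\label{t:snake}
Let $\G=\Z^d$ with the nearest-neighbour generators, $d\ge5$ and $\lambda=\mu$. For both chains, as $N\to\infty$,
$$\big(\gamma_N(X_{\fl{N^2t}})\big)_{t\ge0}\Rightarrow(W_t)_{t\ge0}$$
for the Skorokhod topology, jointly with (\ref{eq:main}) for $n=\fl{N^2}$.
\end{theorem}

In particular, the set of lattice sites touched during $n$ steps, multiplied by $\sqrt{d/D}\,n^{-1/4}$, converges in law for the Hausdorff distance to $\{W_t(\zeta_t),\,t\le1\}$.

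Our estimates also give the constant in the prediction of \cite{BS}. For $\lambda>\mu$, run the Berretti--Sokal chain in equilibrium and set
$$\bar n:=\E|X_0|,\qquad \tau_{\rm int}:=\lim_{n\to\infty}\frac{{\rm Var}(|X_0|+\dots+|X_{n-1}|)}{2n\,{\rm Var}|X_0|}.$$

\begin{theorem}\label{t:auto}
Under (\ref{eq:bubble}), $\tau_{\rm int}\sim4\bar n^2/\sigma^2$ as $\lambda\downarrow\mu$.
\end{theorem}

These results say nothing about $\Z^d$ for $d\le4$, where (\ref{eq:bubble}) is expected to fail.

Here is the idea of the proof. The Green function of a reversible chain on a tree is a sum, along an ancestral line, of weights of subtrees. We show that convergence of this Green function in $L^1$ is enough for a scaling limit. In $\T$, the weight of the subtree above $x$ is asymptotically proportional to the probability that an infinite self-avoiding walk continues $x$. We therefore need a law of large numbers for these probabilities along a typical word. We obtain it by showing that (\ref{eq:bubble}) leaves room for only one infinite self-avoiding walk, and that this walk is ergodic.

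Section~\ref{s:prelim} gathers facts on self-avoiding walks and on the snake. Section~\ref{s:criterion} proves the criterion, and Section~\ref{s:infinite} constructs $\Q$. The three theorems are proved in Sections~\ref{s:proof}, \ref{s:snake} and \ref{s:auto}.

\section{Preliminaries}\label{s:prelim}

The parameter $N\ge1$ is real, and $C$ denotes constants that do not depend on it. Let $\mathsf P_n$ be the uniform law on the self-avoiding words of length $n$, with expectation $\mathsf E_n$. The next result, from \cite{HS} (see also \cite[Section 6.1]{MS}), is needed only for $\Z^d$.

\medskip
{\bf Theorem A \cite{HS}} {\it On $\Z^d$ with $d\ge5$, the bubble condition holds, and there is $D\in(0,\infty)$ with $\mathsf E_n|\bar x|^2\sim Dn$. Under $\mathsf P_n$, the path $\gamma_n(x)$ converges in law to a standard Brownian motion on $[0,1]$.}

\subsection{Consequences of the bubble condition}

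Assume (\ref{eq:bubble}). Then $\mu>1$, since otherwise $G\ge1$ everywhere. Put $a_n:=c_n\mu^{-n}$. For $x=s_1\cdots s_n$, let $x^\dagger:=s_n^{-1}\cdots s_1^{-1}$. Reversal preserves $\T$, and for self-avoiding $x$ and $y$, the word $xy$ is self-avoiding if and only if $x^\dagger\perp y$.

Suppose that two self-avoiding words $x,y$, finite or infinite, have finitely many common sites. Cutting both at the last site of $x$ that belongs to $y$ gives
\begin{equation}\label{eq:cut}
x=x'x'',\qquad y=y'y'',\qquad \overline{x'}=\overline{y'},\qquad x''\perp y''.
\end{equation}
The following lemma is known; its two steps come from \cite{BFF} and \cite{Hut}.

\begin{lemma}\label{l:an}
For all $n$, we have $1\le a_n\le C_0:=\ee\B^2$.
\end{lemma}

\begin{proof}
The lower bound follows from $a_{n+k}\le a_na_k$. Let $\chi(t):=\sum a_nt^n$ for $t\in(0,1)$. By (\ref{eq:cut}), $\chi(t)^2\le\B\sum(n+1)a_nt^n=\B\,(t\chi)'(t)$. Thus $-(1/(t\chi))'\ge1/(\B t^2)$, and integration from $t$ to $1$ gives $\chi(t)\le\B/(1-t)$. Next, $2(a_nt^n)^{1/2}\le a_kt^k+a_{n-k}t^{n-k}$ for $0\le k\le n$. Summing over $k$ yields $(n+1)(a_nt^n)^{1/2}\le\chi(t)$. Take $t=n/(n+1)$.
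\end{proof}

Let $\partial\T$ be the set of infinite self-avoiding words and $\overline\T:=\T\cup\partial\T$. For $x\in\T$, let $[x]$ be the set of elements of $\overline\T$ that begin with $x$. We give $\overline\T$ the usual compact topology, in which the sets $[x]$ are open and closed and finite words are isolated. A measure $\rho$ on $\overline\T$, with total mass $\|\rho\|$, is called \emph{$C$-regular} if $\rho([x])\le C\mu^{-|x|}$ for all $x\in\T$. For instance, $\delta_z$ is $\mu^{|z|}$-regular. We write $x\perp_ky$ when $x|_k\perp y|_k$.

\begin{lemma}\label{l:local}
There is a sequence $\eps_k\to0$ such that, for all $C$-regular $\rho$ and $\rho'$,
$$\rho\otimes\rho'\,(x\perp_ky,\ x\not\perp y)\le C^2\eps_k.$$
Consequently, if $C$-regular measures $\rho_N,\rho_N'$ converge weakly to $\rho,\rho'$, then the restriction of $\rho_N\otimes\rho_N'$ to $\{x\perp y\}$ converges weakly to that of $\rho\otimes\rho'$.
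\end{lemma}

\begin{proof}
On the event in question, $x$ and $y$ have prefixes with the same endpoint, one of which is longer than $k$. The union bound gives the inequality with
$$\eps_k:=2\sum_vG(v)\sum_{x\in\T:\ \bar x=v,\ |x|>k}\mu^{-|x|},$$
which tends to $0$ by dominated convergence. The second claim follows because $\rho,\rho'$ are $C$-regular and $\{x\perp_ky\}$ is open and closed.
\end{proof}

\subsection{The Green operator of the snake}

We allow $d=0$, in which case $\W=[0,\infty)$ and the snake is just its lifetime. Let ${\bf 0}$ be the path of lifetime $0$, $w|_r$ the restriction of $w$ to $[0,r]$, and $w\oplus w'$ the concatenation. Let $\beta$ be a standard Brownian motion in $\R^d$.

Fix $\sigma>0$ and $K\ge1$. Let $\C$ be the Banach space of bounded uniformly continuous functions on $\{w:\zeta_w\le K\}$. For $g\in\C$, define
\begin{gather*}
M(g):=\frac1K\int_0^K\E[g(\beta|_h)]\,dh,\qquad Jg(w):=\int_0^{K-\zeta_w}\E[g(w\oplus\beta|_h)]\,dh,\\
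\U g(w):=\frac2{\sigma^2}\int_0^{\zeta_w}Jg(w|_r)\,dr.
\end{gather*}
The distance between $w\oplus\beta|_h$ and $w'\oplus\beta|_h$ is at most $\dist(w,w')$ plus the modulus of continuity of $\beta|_K$ at $|\zeta_w-\zeta_{w'}|$. Hence $J$ and $\U$ map $\C$ into $\C$. Moreover $\|\U\|\le K^2/\sigma^2$.

Let $W^K$ be the snake whose lifetime $\zeta$ is a Brownian motion of variance $\sigma^2$ reflected at both $0$ and $K$. Let $V_\alpha f(w)$ be the expectation of $f(W^K)$ at an independent exponential time of parameter $\alpha$, starting from $w$.

\begin{lemma}\label{l:snake}
Let $0<\alpha<\sigma^2/(2K^2)$ and $f\in\C$. There exist $g\in\C$ with $M(g)=0$ and $u_0\in\R$ such that
$$V_\alpha f=u_0+\U g,\qquad f=V_\alpha f+g/\alpha.$$
\end{lemma}

\begin{proof}
Start from $w$. Let $I_s:=\min_{[0,s]}\zeta$, and let $\tau_0$ be the first zero of $\zeta$. For $r\le\zeta_w$, the Green function of $\zeta$ killed at $r$ is $2\sigma^{-2}(\min(\zeta_w,h)-r)$ for $h\in[r,K]$. So the mean occupation measure of $(I_s,\zeta_s)$ before $\tau_0$ is $2\sigma^{-2}dr\,dh$ on $\{0<r<\zeta_w,\ r<h<K\}$. Given $\zeta$, the path $W^K_s$ has the law of $w|_{I_s}\oplus\beta|_{\zeta_s-I_s}$. Therefore
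$$\E_w\int_0^{\tau_0}g(W^K_s)\,ds=\U g(w)\qquad(g\in\C).$$
Suppose that $M(g)=0$. Fix $t$, and let $\tau'$ be the first zero of $\zeta$ after $t$. For $s\ge\tau_0$, the conditional mean of $g(W_s^K)$ given $\zeta$ is $\hat g(\zeta_s)$, where $\hat g(h):=\E[g(\beta|_h)]$. The function $v(h):=2\sigma^{-2}\int_0^hdr\int_r^K\hat g$ satisfies $v'(0)=v'(K)=0$, so $v(\zeta_s)+\int_0^s\hat g(\zeta_r)dr$ is a martingale. Optional stopping gives $\E_w\int_{\tau_0}^{\tau'}g(W^K_s)ds=0$. By the Markov property at time $t$,
$$\U g(w)=\E_w\Big[\int_0^tg(W^K_s)\,ds+\U g(W^K_t)\Big].$$
Integrating against $\alpha\ee^{-\alpha t}dt$, we get $\U g=V_\alpha(\U g+g/\alpha)$.

Finally, $g\mapsto\alpha\big(f-\U g-M(f-\U g)\big)$ is a contraction of $\{g\in\C:M(g)=0\}$. Its fixed point satisfies $f=u_0+\U g+g/\alpha$ with $u_0:=M(f-\U g)$. Apply $V_\alpha$ to this identity.
\end{proof}

\section{A criterion on an arbitrary tree}\label{s:criterion}

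In this section only, $\T$ is any infinite locally finite tree with root $e$, and $\lambda>1$. We write $z\le x$ if $z$ is an ancestor of $x$ or $z=x$, and $x|_j$ for the ancestor of $x$ at height $j$. Let $\pi$ be a function on $\T$ with $\pi(x)\ge\lambda^{-|x|}(1+\nu(x)/\lambda)$. From a vertex $y$, the chain $X$ crosses each adjacent edge $\{x_*,x\}$, $x\ne e$, with probability $\lambda^{-|x|}/\pi(y)$, and otherwise stays at $y$. It is reversible for $\pi$.

The vertices carry labels $\ell(x)\in\R^d$, with $d\ge0$ and $\ell(e)=0$. Let $\gamma_N(x)$ be the piecewise linear path of lifetime $|x|/N$ with value $N^{-1/2}\ell(x|_j)$ at time $j/N$. Let $\|w\|_{1/4}$ denote the H\"older seminorm of order $1/4$.

Given $K$, let $\T_N:=\{x:|x|\le KN\}$, and let $m_N$ be the probability on $\T_N$ proportional to $\pi$. For a function $f$ on $\T_N$, put
\begin{equation}\label{eq:UN}
\U_Nf(x):=\frac1{N^2}\sum_{e\ne z\le x}\lambda^{|z|}\sum_{y\in\T_N,\ y\ge z}\pi(y)f(y).
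\end{equation}
For $f\in\C$, we write $f_N\leadsto f$ if $f_N-f\circ\gamma_N$ tends to $0$ in $L^1(m_N)$.

\begin{theorem}\label{t:criterion}
Let $\sigma>0$. Suppose that for every integer $K\ge1$ and every $g\in\C$, as $N\to\infty$,
\begin{itemize}
\item[(i)] $m_N(g\circ\gamma_N)\to M(g)$;
\item[(ii)] $\U_N(g\circ\gamma_N)\leadsto\U g$;
\item[(iii)] $m_N(\|\gamma_N\|_{1/4}^{32})$ stays bounded.
\end{itemize}
Then, for the chain started from $e$, the process $Z^N_t:=\gamma_N(X_{\fl{N^2t}})$ converges in law to $W$, jointly with (\ref{eq:main}) for $n=\fl{N^2}$.
\end{theorem}

When $d=0$, condition (iii) is empty, and (i) and (ii) involve only heights.

\begin{proof}
Fix $K$. Until the last two steps, we replace every jump out of $\T_N$ by a pause. The resulting transition matrix $P_N$ is reversible for $m_N$. Let $\tau$ be the hitting time of $e$. The function $u=\U_Nf$ vanishes at $e$, and (\ref{eq:UN}) shows that
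\begin{equation}\label{eq:poisson}
N^2(I-P_N)u=f
\end{equation}
away from $e$. If $m_N(f)=0$, then (\ref{eq:poisson}) holds at $e$ too, because both sides have mean zero. In particular $\E_x[\tau]=N^2\U_N1(x)$, so (ii) gives
\begin{equation}\label{eq:tau}
\E_{m_N}[\tau]\le CN^2.
\end{equation}

\noindent{\it Tightness.} Start the chain from $m_N$. We use the forward-backward decomposition of Lyons and Zheng \cite{LZ}. Let $\delta(x):=\E_x|X_1|-|x|$ and
$$\xi_r:=|X_{r+1}|-|X_r|-\delta(X_r),\qquad\hat\xi_r:=|X_r|-|X_{r+1}|-\delta(X_{r+1}).$$
The $\xi_r$ are bounded martingale differences, and so are the $\hat\xi_r$ in reversed time. Moreover,
$$2(|X_l|-|X_i|)=\sum_{r=i}^{l-1}(\xi_r-\hat\xi_r)+\delta(X_i)-\delta(X_l).$$
For $i<j$, put $s:=(j-i)/N^2$, and let $\Delta$ be the oscillation of $|X|/N$ on $[i,j]$. The inequalities of Doob and Burkholder give $\E[\Delta^q]\le C_qs^{q/2}$ for $q\ge2$. The vertices $X_i$ and $X_j$ have the same ancestor at height $\min_{[i,j]}|X|$, so
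$$\dist(\gamma_N(X_i),\gamma_N(X_j))\le\Delta+\big(\|\gamma_N(X_i)\|_{1/4}+\|\gamma_N(X_j)\|_{1/4}\big)\Delta^{1/4}.$$
By (iii) and the Cauchy--Schwarz inequality, the $16$th moment of this distance is at most $Cs^2$ for $s\le1$. Kolmogorov's chaining argument then controls the modulus of continuity of $Z^N$, and its marginals are tight by (i). Hence $Z^N$ is tight and its limit points are continuous \cite[Sections 3.7 and 3.10]{EK}. By (\ref{eq:tau}), the same is true after a shift by $\tau/N^2$. The shifted chain is the chain started from $e$.

\medskip
\noindent{\it The law at a geometric time.} Fix $\alpha>0$. Let $\Theta$ be independent of $X$, with $\P(\Theta\ge j)=(1+\alpha/N^2)^{-j}$ for $j\ge0$. The kernel $V^N_\alpha(x,y):=\P_x(X_\Theta=y)$ is the matrix $\alpha(\alpha+N^2(I-P_N))^{-1}$. It is reversible for $m_N$ and contracts $L^1(m_N)$.

By lack of memory, $V^N_\alpha(x,e)=\P_x(\tau\le\Theta)V^N_\alpha(e,e)$. Averaging over $x$ gives $m_N(e)=\P_{m_N}(\tau\le\Theta)V^N_\alpha(e,e)$. Reversibility, Jensen's inequality and (\ref{eq:tau}) now yield
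\begin{equation}\label{eq:dom}
V^N_\alpha(e,x)=\frac{m_N(x)V^N_\alpha(x,e)}{m_N(e)}\le\frac{m_N(x)}{\P_{m_N}(\tau\le\Theta)}\le\ee^{C\alpha}m_N(x).
\end{equation}

\noindent{\it Identification of the limit.} Let $\alpha<\sigma^2/(2K^2)$ and $f_N\leadsto f\in\C$. Take $g$ and $u_0$ from Lemma~\ref{l:snake}, and set
$$g_N:=g\circ\gamma_N-m_N(g\circ\gamma_N),\qquad u_N:=u_0+\U_Ng_N.$$
By (i) and (ii), $g_N\leadsto g$ and $u_N\leadsto V_\alpha f$. So $r_N:=f_N-u_N-g_N/\alpha$ tends to $0$ in $L^1(m_N)$. Equation (\ref{eq:poisson}) says that $V^N_\alpha f_N=u_N+V^N_\alpha r_N$. Using the contraction property, (\ref{eq:dom}) and $u_N(e)=u_0=V_\alpha f({\bf 0})$, we obtain
$$V^N_\alpha f_N\leadsto V_\alpha f\in\C,\qquad V^N_\alpha f_N(e)\to V_\alpha f({\bf 0}).$$
The relation $\leadsto$ is preserved under multiplication by elements of $\C$. By induction, for $f_1,\dots,f_k\in\C$ and small $\alpha_1,\dots,\alpha_k>0$,
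$$V^N_{\alpha_1}\big((f_1\circ\gamma_N)\cdots V^N_{\alpha_k}(f_k\circ\gamma_N)\big)(e)\to V_{\alpha_1}\big(f_1\cdots V_{\alpha_k}f_k\big)({\bf 0}).$$
Let $Z$ be a limit point of $Z^N$ started from $e$. The variable $\Theta/N^2$ is asymptotically exponential. So the last display says that the bounded continuous function
$$(t_1,\dots,t_k)\mapsto\E\prod_{i\le k}f_i(Z_{t_1+\dots+t_i})$$
has the same Laplace transform, on an open set, as its analogue for $W^K$ started from ${\bf 0}$. Hence $Z$ has the law of $W^K$.

\medskip
\noindent{\it Removing the barrier.} The original and modified chains agree until they reach height $\fl{KN}$, and $W$ agrees with $W^K$ until the lifetime reaches $K$. For each $T$, the probability that $\sigma|B|$ reaches $K-1$ before time $T$ vanishes as $K\to\infty$. This proves $Z^N\Rightarrow W$ for the original chain.

\medskip
\noindent{\it The trace.} Let $z$ be a descendant of $y$ at distance $L\ge1$. By reversibility, the chain started from $y$ hits $z$ before its next visit to $y$ with probability at most $\lambda^{-|z|}/\pi(y)\le\lambda^{-L}$. So it hits $z$ within $n$ steps with probability at most $n\lambda^{-L}$.

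For $i\le j\le n$, the last common ancestor $X_i\wedge X_j$ has height at least $\min_{[i,j]}|X|$. Suppose that its height exceeds this minimum by $L$ or more, and let $l\in[i,j]$ attain the minimum. Then some descendant of $X_l$ at distance $L$ is visited both before time $l$ and between times $l$ and $n$. There are at most $n+1$ choices for $l$, and at most $n+1$ vertices visited before $l$. By the Markov property, the probability that such a pair $(i,j)$ exists is at most $(n+1)^3\lambda^{-L}$.

Take $L=\lceil4\log_\lambda n\rceil$. With probability tending to one, for all $i\le j\le n$, the distance from $X_i$ to $X_j$ is within $2L$ of $|X_i|+|X_j|-2\min_{[i,j]}|X|$. In a Skorokhod representation of $Z^N\Rightarrow W$, match $X_{\fl{nt}}$ with the class of $t$ in $\mathcal T_{|{\bf B}|}$. After rescaling, the distortion of this correspondence tends to $0$ in probability. This gives (\ref{eq:main}).
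\end{proof}

\section{Description of the infinite self-avoiding walk}\label{s:infinite}

We return to the tree of self-avoiding words and assume (\ref{eq:bubble}). On $\Z^d$, the infinite self-avoiding walk was constructed with the lace expansion by Lawler \cite{Law} in high dimension and by Hara and Slade \cite{HS} for $d\ge5$. Markering \cite{Mar} constructed its two-sided version and proved ergodicity by a coupling, starting from the estimates of \cite{HS}. We need a uniqueness statement, under (\ref{eq:bubble}) alone. Our argument is modelled on the conformal measures of Patterson and Sullivan and on Hopf's comparison of forward and backward averages.

A finite measure $Q$ on $\partial\T$ is called \emph{conformal} if, for all $x\in\T$ and all Borel $f\ge0$,
\begin{equation}\label{eq:conf}
\int_{[x]}f\,dQ=\mu^{-|x|}\int f(x\omega)\ind{x^\dagger\perp\omega}\,Q(d\omega).
\end{equation}
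Such a measure is $\|Q\|$-regular.

Fix $K\ge1$. A sequence of functions $\Phi_N:\T\to[0,1]$, vanishing outside $\T_N$, is called \emph{slowly varying} if, for each $x\in\T$,
$$\frac1N\sum_{y:\ xy\in\T}\mu^{-|y|}\,|\Phi_N(xy)-\Phi_N(y)|\to0.$$
We set
$$\rho_N^\Phi:=\frac1N\sum_{y\in\T}\mu^{-|y|}\Phi_N(y)\,\delta_y,$$
and write $\rho_N$ when $\Phi_N$ is the indicator of $\T_N$. By Lemma~\ref{l:an}, this indicator is slowly varying, $\|\rho_N\|\ge K$, and every $\rho^\Phi_N$ is $C_0(K+1)$-regular. Note also that $\rho_N$ is invariant under reversal.

\begin{lemma}\label{l:limit}
If $\Phi_N$ is slowly varying, then every weak limit point of $\rho^\Phi_N$ is conformal.
\end{lemma}

\begin{proof}
A finite word is isolated and has mass at most $1/N$, so limit points are carried by $\partial\T$. For $xy\in\T$, slow variation gives
$$\rho^\Phi_N([xy])=\mu^{-|x|}\rho^\Phi_N\big(\omega\in[y],\ x^\dagger\perp\omega\big)+o(1).$$
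Lemma~\ref{l:local}, with $\delta_{x^\dagger}$ as one of the two measures, allows us to pass to the limit. This is (\ref{eq:conf}) for indicators of cylinders, which is enough.
\end{proof}

A doubly infinite self-avoiding word $(s_i)_{i\in\Z}$ is the same thing as a pair $\omega^-\perp\omega^+$ in $\partial\T$, where $\omega^+=s_1s_2\cdots$ and $\omega^-=s_0^{-1}s_{-1}^{-1}\cdots$. For conformal $Q$ and $Q'$, let $\mathbb M_{Q,Q'}$ be the restriction of $Q\otimes Q'$ to $\{\omega^-\perp\omega^+\}$, viewed as a measure on such words.

\begin{proposition}\label{p:unique}
There is exactly one conformal probability measure $\Q$. It satisfies $\Q[p]\ge1/\B$. The probability measure $\mathbb P:=\mathbb M_{\Q,\Q}/\Q[p]$ is invariant and ergodic under the shift.
\end{proposition}

\begin{proof}
Existence follows from Lemma~\ref{l:limit} applied to $\rho_N$. Let $Q$ and $Q'$ be non-zero conformal measures.

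\medskip
\noindent{\it Invariance.} Fix $s\in S$. By (\ref{eq:conf}) for $Q'$, the restriction of $\mathbb M_{Q,Q'}$ to $\{s_1=s\}$ is described as follows. Take $(\omega,\omega')$ under $\mu^{-1}Q\otimes Q'$, form the word $\omega^\dagger s\,\omega'$ with the middle letter in position $1$, and keep it if it is self-avoiding. By (\ref{eq:conf}) for $Q$, the restriction to $\{s_0=s\}$ has the same description with the middle letter in position $0$. Summing over $s$ shows that $\mathbb M_{Q,Q'}$ is invariant under the shift.

\medskip
\noindent{\it Gluing.} Under $Q\otimes Q'$, the number of common sites has integral at most $\|Q\|\|Q'\|\B$, so it is finite almost everywhere. Let $E\subset\partial\T\times\partial\T$ be a Borel set that is stable under deletion of finite prefixes in each coordinate. By (\ref{eq:cut}) and (\ref{eq:conf}),
\begin{equation}\label{eq:glue}
Q\otimes Q'(E)\le\sum_{x,y\in\T:\ \bar x=\bar y}\mu^{-|x|-|y|}\,\mathbb M_{Q,Q'}(E)=\B\,\mathbb M_{Q,Q'}(E).
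\end{equation}
Taking for $E$ the whole space gives
\begin{equation}\label{eq:pos}
\|\mathbb M_{Q,Q'}\|\ge\|Q\|\|Q'\|/\B>0.
\end{equation}

\noindent{\it Ergodicity.} Let $f$ be a function on $S^k$. For $\omega=\omega_1\omega_2\cdots$, define
$$f^+(\omega):=\limsup_n\frac1n\sum_{j<n}f(\omega_{j+1}\cdots\omega_{j+k}),$$
and define $f^-$ in the same way with each block replaced by its reversal. For an invertible map preserving a finite measure, forward and backward Birkhoff averages agree almost everywhere. Hence $E:=\{f^-(\omega^-)\ne f^+(\omega^+)\}$ is negligible for $\mathbb M_{Q,Q'}$. This set is stable under deletion of prefixes, so by (\ref{eq:glue}) it is negligible for the \emph{product} measure $Q\otimes Q'$.

It follows that $f^-$ under $Q$ and $f^+$ under $Q'$ are almost everywhere equal to one and the same constant. Changing one measure at a time shows that this constant depends on neither $Q$ nor $Q'$. Since $f$ was arbitrary, $\mathbb M_{Q,Q'}/\|\mathbb M_{Q,Q'}\|$ is ergodic and does not depend on $(Q,Q')$.

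\medskip
\noindent{\it Uniqueness.} Let $q(\omega):=Q(\omega':\omega'\perp\omega)$. The marginals of $\omega^+$ under $\mathbb M_{Q,Q}$ and $\mathbb M_{Q,Q'}$ are $q\cdot Q$ and $q\cdot Q'$. By the previous step, $q\cdot(Q'-aQ)=0$ for some $a>0$. The signed measure $Q'-aQ$ satisfies (\ref{eq:conf}) for bounded $f$. So does its total variation $Q''$, because $\omega\mapsto x\omega$ is injective. Now $\|\mathbb M_{Q,Q''}\|=\int q\,dQ''=0$, and (\ref{eq:pos}) forces $Q''=0$. Thus $Q'=aQ$.

Finally, $\Q[p]=\|\mathbb M_{\Q,\Q}\|\ge1/\B$ by (\ref{eq:pos}).
\end{proof}

Put $A:=1/\Q[p]$. Since $\Q[p]^2\le\Q[p^2]\le\Q[p]$, the ratio $\Q[p]^2/\Q[p^2]$ in (\ref{eq:sigma}) lies in $[1/\B,1]$.

\begin{corollary}\label{c:limit}
If $\Phi_N$ is slowly varying, then $\rho^\Phi_N-\|\rho^\Phi_N\|\,\Q$ tends weakly to $0$. Moreover, $\rho_N\to KA\,\Q$, and
\begin{equation}\label{eq:cesaro}
\frac1N\sum_{n\le N}a_n\to A.
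\end{equation}
\end{corollary}

\begin{proof}
The first claim follows from compactness, Lemma~\ref{l:limit} and uniqueness. Next, (\ref{eq:conf}) gives $\mu^{-|y|}p(y)=\Q([y^\dagger])$. Hence
$$\rho_N\otimes\Q\,(y\perp\omega)=\frac1N\sum_{y\in\T_N}\Q([y^\dagger])=\frac{\fl{KN}+1}N\to K.$$
If $a\Q$ is a limit point of $\rho_N$, Lemma~\ref{l:local} then shows that $a\,\Q[p]=K$. The case $K=1$ gives (\ref{eq:cesaro}).
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

We check the assumptions of Theorem~\ref{t:criterion} with $\lambda=\mu$. The reversible measure is $\pi(x)=\mu^{-|x|}(1+\nu(x)/\mu)$ for the biased walk, and $\pi(x)=\kappa\mu^{-|x|}$ for the Berretti--Sokal chain. In both cases $m_N\le C\rho_N$.

Theorem~\ref{t:main} only requires $d=0$. With Theorem~\ref{t:snake} in mind, we allow labels of the form $\ell(s_1\cdots s_n)=\ell(s_1)+\dots+\ell(s_n)$. Then $\gamma_N$ is defined on all finite words, $\gamma_N(xy)=\gamma_N(x)\oplus\gamma_N(y)$, and
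\begin{equation}\label{eq:steps}
\dist(\gamma_N(xy),\gamma_N(y))+\dist(\gamma_N(yx),\gamma_N(y))\le C|x|N^{-1/2}.
\end{equation}
We assume that for each $K$ one can couple $y\sim\mathsf P_n$ with $\beta$ in such a way that
\begin{equation}\label{eq:donsker}
\sup_{n\le KN}\E\big[1\wedge\dist(\gamma_N(y),\beta|_{n/N})\big]\to0.
\end{equation}
This is trivially true when $d=0$.

Fix $K$ and $g\in\C$. For $z\in\T_N$, define
$$J_N(z):=\frac1N\sum_{y\in\T:\ |y|\le KN-|z|}\ind{z^\dagger\perp y}\,\mu^{-|y|}g(\gamma_N(zy)).$$
Let $p_k(x):=\Q(\omega:\omega\perp_kx)$. This function depends only on $x|_k$, and it decreases to $p$ as $k\to\infty$. The first lemma separates the influence of the last letters of $z$ from that of its large-scale shape.

\begin{lemma}\label{l:factor}
We have $J_N(e)\to AK\,M(g)$, and
$$\lim_{k\to\infty}\limsup_{N\to\infty}\int\big|J_N(z)-A\,p_k(z^\dagger)\,Jg(\gamma_N(z))\big|\,\rho_N(dz)=0.$$
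\end{lemma}

\begin{proof}
By linearity we may take $0\le g\le1$. Define $J_{N,k}$ like $J_N$, with $\perp_k$ in place of $\perp$. By Lemma~\ref{l:local} and the invariance of $\rho_N$ under reversal, $\int|J_N-J_{N,k}|\,d\rho_N\le C\eps_k$. Also, $J_N(e)=J_{N,k}(e)$, $p_k(e)=1$ and $Jg({\bf 0})=KM(g)$. It therefore suffices to show that, for fixed $k$ and any sequence $z_N\in\T_N$,
\begin{equation}\label{eq:unif}
J_{N,k}(z_N)-A\,p_k(z_N^\dagger)\,Jg(w_N)\to0,\qquad\text{where } w_N:=\gamma_N(z_N).
\end{equation}
Passing to a subsequence, we may assume that $z_N^\dagger|_k$ is a fixed word $v$. Set
$$\Phi_N(y):=g(w_N\oplus\gamma_N(y))\,\ind{|y|\le KN-|z_N|}.$$
This sequence is slowly varying, by (\ref{eq:steps}), the uniform continuity of $g$ and Lemma~\ref{l:an}. Corollary~\ref{c:limit} gives
$$J_{N,k}(z_N)=\rho_N^\Phi(y:y\perp_kv)=p_k(v)\,\|\rho^\Phi_N\|+o(1).$$
Let $\psi_N(h):=\E[g(w_N\oplus\beta|_h)]$. By (\ref{eq:donsker}),
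$$\|\rho_N^\Phi\|=\frac1N\sum_{n\le KN-|z_N|}a_n\,\psi_N(n/N)+o(1).$$
The functions $\psi_N$ are uniformly bounded and equicontinuous. By (\ref{eq:cesaro}), the right-hand side is $A\,Jg(w_N)+o(1)$. This proves (\ref{eq:unif}).
\end{proof}

The second lemma averages the local factor along ancestral lines. Let $b_k$ be the mean of $p_k(\omega^-)$ under $\mathbb P$.

\begin{lemma}\label{l:lln}
For each $k$, as $N\to\infty$,
$$\int\Big|\frac1N\sum_{e\ne z\le x}\big(p_k(z^\dagger)-b_k\big)\,Jg(\gamma_N(z))\Big|\,\rho_N(dx)\to0.$$
\end{lemma}

\begin{proof}
Fix an integer $L$. Let $\theta$ be the map on $\overline\T$ that deletes the first letter, with $\theta e=e$, and put
$$\Delta_L(\omega):=\Big|\frac1L\sum_{i<L}p_k(\theta^i\omega)-b_k\Big|.$$
This function depends only on $\omega|_{L+k}$. By (\ref{eq:steps}), $Jg(\gamma_N(z))$ changes by $o(1)$, uniformly, when at most $L$ letters are removed from the end of $z$. Averaging over $L$ consecutive ancestors, we see that the integrand is at most
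$$\frac CN\sum_{z\le x}\Delta_L(z^\dagger)+o(1),$$
uniformly in $x\in\T_N$. Write $x=zy$ and use reversal. The integral of the first term is at most
$$C\iint\Delta_L(z)\ind{z\perp y}\,\rho_N(dz)\rho_N(dy).$$
By Lemma~\ref{l:local} and Corollary~\ref{c:limit}, this converges to a constant, independent of $L$, times the mean of $\Delta_L(\omega^-)$ under $\mathbb P$. That mean tends to $0$ as $L\to\infty$, by Proposition~\ref{p:unique} and the ergodic theorem.
\end{proof}

\noindent{\it Proof of Theorem~\ref{t:main}}. We first claim that, uniformly in $z\in\T_N$,
\begin{equation}\label{eq:pi}
\mu^{|z|}\sum_{y\in\T_N,\ y\ge z}\pi(y)\,g(\gamma_N(y))=\kappa NJ_N(z)+o(N).
\end{equation}
For the Berretti--Sokal chain there is no error term. For the biased walk, $\pi(y)$ is $\mu^{-|y|}$ plus the sum of $\mu^{-|y'|}$ over the children $y'$ of $y$. In the latter sum we replace $g(\gamma_N(y))$ by $g(\gamma_N(y'))$ when $y'\in\T_N$. By (\ref{eq:steps}) and Lemma~\ref{l:an}, this costs $o(N)$, while the first and last generations contribute $O(1)$. This proves (\ref{eq:pi}) with $\kappa=2$.

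Take $z=e$ in (\ref{eq:pi}) and divide by the same identity for $g=1$. By Lemma~\ref{l:factor}, this gives condition (i).

For condition (ii), equations (\ref{eq:UN}) and (\ref{eq:pi}) give, uniformly in $x\in\T_N$,
$$\U_N(g\circ\gamma_N)(x)=\frac\kappa N\sum_{e\ne z\le x}J_N(z)+o(1).$$
Since $\rho_N$ is regular, any function $F\ge0$ on $\T_N$ satisfies
$$\int\frac1N\sum_{z\le x}F(z)\,\rho_N(dx)=\frac1N\sum_zF(z)\rho_N([z])\le C\int F\,d\rho_N.$$
So Lemma~\ref{l:factor} allows us to replace $J_N(z)$ by $A\,p_k(z^\dagger)Jg(\gamma_N(z))$. Lemma~\ref{l:lln} then allows us to replace $p_k(z^\dagger)$ by $b_k$. The total error in $L^1(\rho_N)$ vanishes as $N\to\infty$ and then $k\to\infty$. What remains is a Riemann sum. By (\ref{eq:steps}), it is uniformly close to
$$\kappa A\,b_k\int_0^{|x|/N}Jg(\gamma_N(x)|_r)\,dr.$$
Under $\mathbb P$, the law of $\omega^-$ is $p\cdot\Q/\Q[p]$. Therefore
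$$\kappa A\,b_k\to\kappa\,\frac{\Q[p^2]}{\Q[p]^2}=\frac2{\sigma^2}.$$
As $m_N\le C\rho_N$, condition (ii) holds. For $d=0$ condition (iii) is empty, and Theorem~\ref{t:criterion} with $N=\sqrt n$ completes the proof. \hfill$\Box$

\section{Proof of Theorem \ref{t:snake}}\label{s:snake}

Let $\G=\Z^d$ with $d\ge5$, and $\ell(x):=\sqrt{d/D}\,\bar x$. The bubble condition holds by Theorem~A. In view of Section~\ref{s:proof}, we only have to check (\ref{eq:donsker}) and condition (iii).

By Theorem~A, we can couple $y\sim\mathsf P_n$ with $\beta$ so that $\dist(\gamma_n(y),\beta|_1)\to0$ in probability. Passing from $\gamma_n$ to $\gamma_N$ by Brownian scaling multiplies this distance by $\sqrt{n/N}\le\sqrt K$. This handles large $n$ in (\ref{eq:donsker}). For bounded $n$, both paths are of size $O(N^{-1/2})$. So (\ref{eq:donsker}) holds.

For (iii) we need high moments. They follow from the second moment and Lemma~\ref{l:an}.

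\begin{lemma}\label{l:moments}
For every $q\ge2$ there is $C_q$ such that, for all $0\le i\le j\le n$,
$$\mathsf E_n\big|\overline{x|_j}-\overline{x|_i}\big|^q\le C_q(j-i)^{q/2}.$$
\end{lemma}

\begin{proof}
Cutting a word into two pieces and using Lemma~\ref{l:an}, we get
\begin{equation}\label{eq:product}
\mathsf P_{n_1+n_2}\le C_0^2\,\mathsf P_{n_1}\otimes\mathsf P_{n_2}.
\end{equation}
Applying this twice reduces the claim to $i=0$ and $j=n$. By Jensen's inequality, we may take $q\ge6$ even and so large that $2C_0^2(2/3)^{q/2}\le1/2$.

Let $Y_n$ be the first coordinate of $\bar x$ under $\mathsf P_n$. It is symmetric, and $\E[Y_n^2]\le Cn$ by Theorem~A. Put $h_n:=1\vee\max_{1\le j\le n}j^{-q/2}\E[Y_j^q]$. H\"older's inequality gives, for even $l\in[2,q]$ and $j\le n$,
$$\E[Y_j^l]\le Cj^{l/2}h_n^{(l-2)/(q-2)}.$$
For $n\ge2$, use (\ref{eq:product}) with $n_1=\fl{n/2}$ and $n_2=n-n_1\le2n/3$. Expand the $q$th power of the sum of the two independent pieces. Odd moments vanish, so
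$$n^{-q/2}\E[Y_n^q]\le\tfrac12h_{n-1}+Ch_{n-1}^{(q-4)/(q-2)}.$$
The right-hand side is at most $h_{n-1}$ once $h_{n-1}$ exceeds some constant. Hence $(h_n)$ is bounded.
\end{proof}

Let $n\le KN$, and let $w=\gamma_N(x)$ with $x\sim\mathsf P_n$. By Lemma~\ref{l:moments} and linear interpolation, $\E|w(r)-w(r')|^{32}\le C|r-r'|^{16}$. Kolmogorov's criterion bounds $\E\|w\|_{1/4}^{32}$ uniformly in $n$ and $N$. Since $m_N\le CN^{-1}\sum_{n\le KN}\mathsf P_n$, condition (iii) holds, and Theorem~\ref{t:criterion} gives Theorem~\ref{t:snake}. \hfill$\Box$

\medskip
Every site of $X_n$ is the tip $\overline{X_k}$ for some $k\le n$, and $w\mapsto w(\zeta_w)$ is continuous. This gives the statement on the set of touched sites made after Theorem~\ref{t:snake}.

\section{Proof of Theorem \ref{t:auto}}\label{s:auto}

Write $\lambda=\mu\ee^{1/N}$. The Berretti--Sokal chain has reversible measure $\pi(x)=\kappa_\lambda\lambda^{-|x|}$, where $\kappa_\lambda:=1+|S|/\lambda\to\kappa$. By (\ref{eq:cesaro}) and Lemma~\ref{l:an}, $\|\pi\|\sim\kappa AN$, and $|X_0|/N$ converges with its moments to a standard exponential variable. Thus $\bar n\sim N$ and ${\rm Var}|X_0|\sim N^2$.

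Let $f(x):=|x|-\bar n$, and let $P$ be the transition operator on $L^2(\pi/\|\pi\|)$. By the spectral theorem,
$$\tau_{\rm int}+\frac12=\frac{\Sigma}{{\rm Var}|X_0|},\qquad\Sigma:=\sup_u\big\{2\langle f,u\rangle-\langle u,(I-P)u\rangle\big\}.$$
By density, we may restrict the supremum to functions $u$ with finitely many non-zero increments $\nabla u(z):=u(z)-u(z_*)$. Put $F(z):=\sum_{y\ge z}\pi(y)f(y)$, so that $F(e)=0$. The expression in braces equals
$$\|\pi\|^{-1}\sum_z\big(2F(z)\nabla u(z)-\lambda^{-|z|}\nabla u(z)^2\big).$$
Optimizing each increment gives $\Sigma=\|\pi\|^{-1}\sum_z\lambda^{|z|}F(z)^2$. With $r:=|z|/N$, this reads
\begin{equation}\label{eq:Sigma}
\Sigma=\frac{\kappa_\lambda^2N^5}{\|\pi\|}\cdot\frac1N\sum_{z\in\T}\mu^{-|z|}\ee^{-r}I_N(z)^2,
\end{equation}
where
$$I_N(z):=\frac1N\sum_{y\in\T:\ z^\dagger\perp y}\mu^{-|y|}\ee^{-|y|/N}\,\frac{|z|+|y|-\bar n}N.$$
Lemma~\ref{l:an} gives $|I_N(z)|\le C(1+r)$. So the terms with $r>R$ contribute $O((1+R)^2\ee^{-R})$ to the second factor of (\ref{eq:Sigma}).

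Fix $K>R\ge1$, and apply Lemma~\ref{l:factor} with $d=0$ and $g(h):=(h-1)\ee^{-h}$. Then $Jg(r)=r\ee^{-r}-K\ee^{-K}$ and, uniformly for $r\le R$,
$$I_N(z)=\ee^rJ_N(z)+O(K\ee^{R-K})+o(1).$$
On $\{r\le R\}$ we may therefore replace $I_N(z)$ by $A\,p_k(z^\dagger)\,r$. Both are bounded by $C(1+R)$, so the resulting error in the second factor vanishes as $N$, $k$ and $K$ tend to infinity in this order. By reversal, Corollary~\ref{c:limit} and (\ref{eq:cesaro}),
$$\frac1N\sum_{|z|\le RN}\mu^{-|z|}\ee^{-r}r^2p_k(z^\dagger)^2\to A\,\Q[p_k^2]\int_0^Rr^2\ee^{-r}dr.$$
Letting $k\to\infty$ and $R\to\infty$, we find that the second factor of (\ref{eq:Sigma}) tends to $2A^3\Q[p^2]$. Hence
$$\Sigma\sim2\kappa A^2\Q[p^2]\,N^4=4N^4/\sigma^2,$$
and so $\tau_{\rm int}\sim4\bar n^2/\sigma^2$. \hfill$\Box$

\end{document}
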